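# ANALYTIC UNIQUELY ERGODIC DIFFEOMORPHISMS ON $\mathbb T^2$ WITH BRJUNO ROTATION NUMBERS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $\mathcal A_\alpha$ be the set of analytic area-preserving conjugates of the rotation $R_\alpha:(x,y)\mapsto(x+\alpha,y)$ of $\mathbb T^2$. Saprykina proved that, for a generic $\alpha$, uniquely ergodic diffeomorphisms are dense in the analytic closure $\overline{\mathcal A_\alpha}$. We construct uniquely ergodic, weakly mixing elements of $\overline{\mathcal A_\alpha}$ for every irrational $\alpha$ that fails Yoccoz's condition $\mathcal H$. This covers all non-Brjuno numbers and also a dense set of Brjuno numbers. For every irrational $\alpha$, Diophantine or not, we find in $\overline{\mathcal A_\alpha}$ a mixing diffeomorphism with exactly two ergodic measures.

## Introduction

Let $\mathrm{Diff}(\mathbb T^2)$ be the space of real-analytic diffeomorphisms of $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ homotopic to the identity, with its inductive limit topology $\tau$ (see Section 1.1). For an irrational $\alpha\in(0,1)$ put
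$$\mathcal A_\alpha=\{Z\circ R_\alpha\circ Z^{-1}\mid Z\in \mathrm{Diff}(\mathbb T^2)\text{ preserves area}\}.$$
We ask for which $\alpha$ the $\tau$-closure $\overline{\mathcal A_\alpha}$ contains a uniquely ergodic map.

Saprykina [S] showed that such maps are dense in $\overline{\mathcal A_\alpha}$ for a dense $G_\delta$-set of $\alpha$. By analogy with a theorem of Rüssmann, she suggested that under a Diophantine or Brjuno condition all elements of $\overline{\mathcal A_\alpha}$ near $\mathcal A_\alpha$ are linearizable. Our main result shows that the Brjuno condition does not exclude unique ergodicity in $\overline{\mathcal A_\alpha}$, even among analytic maps that are $C^\infty$-close to the rotation.

Let $\mathcal H$ be the set of rotation numbers for which every analytic circle diffeomorphism is analytically linearizable. Yoccoz [Y2] described this set arithmetically (see Section 1.2). It is strictly smaller than the set of Brjuno numbers.

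**Theorem A.** *For every irrational $\alpha\notin\mathcal H$, the set $\overline{\mathcal A_\alpha}$ contains diffeomorphisms that are uniquely ergodic and weakly mixing. They are dense in $\overline{\mathcal A_\alpha}$ for the $C^\infty$ topology. If $\alpha$ is not a Brjuno number, they are also dense for $\tau$.*

Non-Brjuno numbers are generic, so the last assertion contains Theorem A of [S]. The main point is the case of Brjuno numbers outside $\mathcal H$, where density for $\tau$ is not expected.

If one extra ergodic measure is allowed, no arithmetic condition is needed.

**Theorem B.** *For every irrational $\alpha$, the set $\overline{\mathcal A_\alpha}$ contains a diffeomorphism that is mixing for the Lebesgue measure, and whose only other ergodic invariant probability measure is the Dirac mass at a fixed point. In particular, $\mathcal A_\alpha$ is never closed.*

We do not know whether $\overline{\mathcal A_\alpha}$ can contain a uniquely ergodic map when $\alpha\in\mathcal H$. The minimal non-ergodic examples of [S] are not considered here.

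The construction in [S] is an analytic version of the method of Anosov and Katok [AK]. Fayad and Saprykina [FS] made it quantitative, and obtained weakly mixing, uniquely ergodic examples when $|\alpha-p/q|<\exp(-q^{1+\delta})$ has infinitely many solutions for some $\delta>0$. They also point out that time changes of linear flows, as in [Sh], give weak mixing when the denominators of the convergents satisfy $\limsup q_n^{-1}\log q_{n+1}>0$. All these numbers are non-Brjuno.

On the cylinder, the disc and the sphere, analytic Anosov–Katok constructions are due to Berger [Be1], [Be2] and Delaporte [D], with rotation numbers chosen in the course of the construction. Fayad and Krikorian [FK] asked, for the disc, whether every non-Brjuno number can be prescribed. Brjuno numbers outside $\mathcal H$ are singled out in [AFLXZ] as an unresolved case for analytic pseudo-rotations of the annulus.

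Our proof of Theorem A borrows from Yoccoz [Y1], [Y2] the idea of building a map from the deepest scale upwards, by cutting, regluing and uniformizing. A related change of complex structure is used in [Be2]. In two complex variables we replace the uniformization theorem by a splitting lemma of Cartan type (compare [Fo]). The new ingredient is the choice of the model maps and of the cuts. Theorem B combines Kochergin's mixing theorem [K] with the remark on time changes in [FS].

## 1. Definitions and plan of the proof

**1.1. Topology.** We use the maximum norm on $\mathbb C^2$, and write $|\cdot|_U$ for the supremum over a set $U$. Let $|\cdot|_r$ be the supremum over $A^r=\{|\mathrm{Im}\,x|,|\mathrm{Im}\,y|<r\}$, and $|\cdot|_0$ the supremum over $\mathbb R^2$. A map of the torus is identified with its lifts.

The space $\mathrm{Diff}_r$ consists of those $F\in\mathrm{Diff}(\mathbb T^2)$ for which $F-\mathrm{id}$ is holomorphic and bounded on $A^r$. The topology $\tau$ is the inductive limit of the topologies of these spaces, as in [S]. We need only two facts: convergence in some $\mathrm{Diff}_r$ implies convergence for $\tau$, and $\tau$ is finer than the $C^\infty$ topology.

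*Remark 1.1.* Our conjugacies are homotopic to the identity, as are those constructed in [S]. Without this requirement, conjugation by $SL(2,\mathbb Z)$ would put every translation into $\overline{\mathcal A_\alpha}$, and the question would be trivial.

The letter $C$ denotes constants that may change from line to line. They are absolute unless a subscript indicates otherwise.

**1.2. The condition $\mathcal H$.** Let $p_n/q_n$ be the convergents of $\alpha$. Put $\alpha_0=\alpha$, $\alpha_{n+1}=\{1/\alpha_n\}$, and
$$\ell_n=\log\frac1{\alpha_n},\qquad N_n=\frac1{\alpha_0\cdots\alpha_{n-1}},\qquad B_n=N_n\sum_{i\ge n}\frac{\ell_i}{N_i}.$$
Then
$$q_n\le N_n\le2q_n,\qquad N_{n+1}=e^{\ell_n}N_n=|q_n\alpha-p_n|^{-1},\qquad N_{n+2}\ge2N_n.$$
The number $\alpha$ is *Brjuno* if $B_0<\infty$. Define
$$Y_n(t)=\begin{cases}e^t,&t\le\ell_n,\\ e^{\ell_n}(t-\ell_n+1),&t\ge\ell_n.\end{cases}$$
Following [Y2, §2.5], we say that $\alpha\in\mathcal H$ if $\alpha$ is Brjuno and for every $m$ there is $n>m$ with $Y_{n-1}\circ\dots\circ Y_m(0)\ge B_n$.

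For example, suppose that the partial quotients satisfy $a_{n+1}=\lceil e^{a_n}\rceil$ for $n\ge m$. Then $\ell_n/N_n\le3/q_{n-1}$, so $\alpha$ is Brjuno. By induction $Y_{n-1}\circ\dots\circ Y_m(0)\le a_n\le\ell_n<B_n$, so $\alpha\notin\mathcal H$. Such numbers are dense in $(0,1)$.

**1.3. Main construction.** At a denominator $q$ we conjugate $R_\alpha$ by a shear along the closed curves $qx+my=\mathrm{const}$. The resulting model map is close to $R_\alpha$ on a complex tube $V$.

Suppose that the deeper scales have already produced a map $G$ close to $R_\alpha$. Conjugating $G$ by the shear would require $G$ to be holomorphic on a huge domain. Instead we cut $V$ along a real hypersurface and reglue it using $G$. For this, $G$ has to be defined only on a tube containing the image of the cut. We choose the cut so that this tube is long and very thin, and we align the next shear with its long axis. Up to small losses, the widths of the successive tubes then follow the maps $Y_n$.

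**1.4. Plan of the article.** Section 2 contains the regluing, and Section 3 shows that the losses do not affect the arithmetic condition. In Sections 4 and 5 we prove the following statement.

**Theorem 1.1.** *Let $\alpha\notin\mathcal H$, $l\in\mathbb N$ and $\varepsilon>0$. There exist $r>0$ and a uniquely ergodic, weakly mixing $F$, which is a limit in $\mathrm{Diff}_r$ of elements of $\mathcal A_\alpha$, such that $\|F-R_\alpha\|_{C^l}<\varepsilon$. If $\alpha$ is not Brjuno, one can prescribe any $r\ge1$ and obtain $|F-R_\alpha|_r<\varepsilon$.*

Theorem B is proved in Section 6, independently of the rest. Section 7 deduces Theorem A from Theorem 1.1.

## 2. The regluing proposition

In this section we work on $\mathbb C\times(\mathbb C/\mathbb Z)$, with coordinates $(u,v)$. Fix real translations
$$S(u,v)=(u+1,v+\nu),\qquad R(u,v)=(u+\delta,v+\nu').$$
The real cylinder modulo $S$ is a torus. Let $\mathcal G$ be the group of real-analytic area-preserving diffeomorphisms of the real cylinder that differ from the identity by an $S$-invariant $\mathbb R^2$-valued function. For $b>0$ put
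$$f(u)=\frac b{2\pi}\sin2\pi u,\qquad \Phi(u,v)=(u,v+f(u)),\qquad M=\Phi^{-1}\circ R\circ\Phi.$$

**Proposition 2.1.** *There is an absolute constant $C_1\geq 1$ with the following property. Let*
$$P\ge100,\qquad 1\le\Delta,\rho\le P,\qquad 0<b,\kappa\le P,\qquad 0\le s_0\le\Delta,\qquad \frac1P\le|\delta|\le\frac1{100}.$$
*Assume that*
$$|\delta|\,b\,e^{2\pi\Delta}\le e^{-50},\tag{2.1}$$
$$b\sinh2\pi s\ge4\pi\kappa s\quad\text{for all }s\ge s_0.\tag{2.2}$$
*Define*
$$U=\{|\mathrm{Im}\,u|<\Delta+10,\ |\mathrm{Im}(v-\kappa u)|<\rho+\kappa s_0+10\},$$
$$V=\{|\mathrm{Im}\,u|<\Delta,\ |\mathrm{Im}\,v|<\rho\}.$$
*Let $G$ be conjugate to $R$ in $\mathcal G$ and holomorphic on $U$, with $|G-R|_U\le P^{-C_1}$. Then there is $\Theta\in\mathcal G$ such that $F=\Theta\circ G\circ\Theta^{-1}$ is holomorphic on $V$, and*
$$|F-M|_V\le P^{-10},\qquad \|\Theta-\Phi^{-1}\|_{C^1}\le P^{-10}.$$

The $C^1$ norm is taken on the real cylinder. The proof consists of two applications of the next lemma.

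A holomorphic map $E$ is *real* if it commutes with complex conjugation. It is *exact* if $E^*(u\,dv)-u\,dv$ is an exact form. Let $\chi:\mathbb R\to[-1,1]$ be even and $1$-Lipschitz, and let $T(u,v)=(u+\lambda,v+\mu)$ be a real translation with $\lambda>0$. Given $a,\Delta,\rho>0$, put
$$D_t=\{|\mathrm{Im}\,u|<\Delta-t,\ \ |\mathrm{Im}\,v|<\rho-t,\ \ -a+t<\mathrm{Re}\,u-\chi(\mathrm{Im}\,u)<a-t\}.$$
Define $D_t^+$ in the same way, with the last bound $a-t$ replaced by $a+\lambda-t$.

**Lemma 2.1.** *There is an absolute constant $C_0$ with the following property. Let $P\ge100$, let $a,\lambda,\Delta,\rho\in[1/P,P]$, and put $\eta=1/(10P)$. Let $E$ be real and exact on $D_0$, with $|E-\mathrm{id}|_{D_0}\le\varepsilon\le P^{-2C_0}$. Then there is a real exact map $\Psi$ on $D_\eta^+$ such that*
$$|\Psi-\mathrm{id}|_{D_\eta^+}\le P^{C_0}\varepsilon,\qquad \Psi\circ T\circ E=T\circ\Psi\ \text{ on }D_{2\eta}.$$

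*Proof.* We use Newton's method. Suppose that $E=\mathrm{id}+(e_1,e_2)$ is real, exact and $\varepsilon$-close to the identity on $D_t$, and let $t+6\theta\le\eta$. In this step the constants in $O(\cdot)$ are of the form $(P/\theta)^C$.

The form
$$E^*(u\,dv)-u\,dv-d(ue_2)=e_1\,dv-e_2\,du+e_1\,de_2$$
has a real primitive $\varphi=O(\varepsilon)$ on $D_{t+\theta}$. With $X_\varphi=(\partial_v\varphi,-\partial_u\varphi)$, Cauchy's estimates give $E=\mathrm{id}+X_\varphi+O(\varepsilon^2)$.

Let $\Gamma$ be the boundary of the projection of $D_{t+2\theta}$ to the $u$-plane. For $u$ inside $\Gamma$,
$$\varphi(u,v)=\frac1{2\pi i}\int_\Gamma\varphi(\zeta,v)\,\frac{e^{-(\zeta-u)^2/P^2}}{\zeta-u}\,d\zeta=\varphi_-(u,v)+\varphi_+(u,v).$$
Here $\varphi_-$ is the contribution of the left side of $\Gamma$, and $\varphi_+$ is that of the other three sides. In the strip $|\mathrm{Im}\,u|<\Delta-t-3\theta$, the function $\varphi_-$ is holomorphic everywhere to the right of the left side. Likewise $\varphi_+$ is holomorphic everywhere to the left of the right side. The Gaussian factor has modulus at most $\exp(4-(\mathrm{Re}(\zeta-u))^2/P^2)$. Therefore
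$$\psi=\sum_{j\ge0}\varphi_-\circ T^j-\sum_{j\ge1}\varphi_+\circ T^{-j}$$
converges and is $O(\varepsilon)$ on $D^+_{t+3\theta}$. It satisfies $\psi\circ T-\psi=-\varphi$ on $D_{t+3\theta}$. Averaging $\psi(z)$ with $\overline{\psi(\bar z)}$, we make it real.

If $\varepsilon$ is below a suitable fixed power of $\theta/P$, the time-one map $\Psi'$ of $X_\psi$ and its inverse are defined on $D^+_{t+5\theta}$. They are real and exact, and equal $\mathrm{id}\pm X_\psi+O(\varepsilon^2)$. On $D_{t+6\theta}$ we obtain a real exact map
$$E'=T^{-1}\Psi'TE\Psi'^{-1}=\mathrm{id}+X_{\psi\circ T+\varphi-\psi}+O(\varepsilon^2)=\mathrm{id}+O(\varepsilon^2).$$

Iterate this step with $\theta_i=2^{-i}\eta/20$, $i\ge0$. The total loss of domain is $0.6\,\eta$, and the errors satisfy $\varepsilon_{i+1}\le(P/\theta_i)^C\varepsilon_i^2$. If $C_0$ is large, induction gives $\varepsilon_i\le4^{-Ci}\varepsilon$, and every step is allowed. The compositions $\Psi_i\circ\dots\circ\Psi_0$ then converge on $D_\eta^+$ to the required map. □

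*Proof of Proposition 2.1.* We may assume that $\delta>0$. Otherwise we change the signs of $u$ and $v$ and replace $S$ by its inverse.

Put $\varepsilon=P^{-C_1}$ and $\rho_1=\rho+\kappa s_0$. Now $O(\varepsilon)$ means a bound $P^C\varepsilon$ with $C$ independent of $C_1$, and $C_1$ will be taken large. We use Lemma 2.1 with $P^3$ in place of $P$, so its loss of domain is much smaller than $\delta$. Maps that are $O(\varepsilon)$-close to the identity can be inverted with a loss of the same order.

*Step 1: straightening $G$.* On the real cylinder, the flux $\int_{\{0\}\times\mathbb R/\mathbb Z}(G^*(u\,dv)-u\,dv)$ is additive under composition. Hence $G$ and $R$ have the same flux, and $R^{-1}G$ is exact on $U$.

Apply Lemma 2.1 in the coordinates $(u,v-\kappa u)$, in which $U$ is a product of strips. Take $\chi=0$, $a=10$, $T=R$ and $E=R^{-1}G$. We obtain a real exact map $W=\mathrm{id}+O(\varepsilon)$ with $WG=RW$. The map
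$$E_1=S^{-1}WSW^{-1}=\mathrm{id}+O(\varepsilon)$$
is real and exact on
$$U_1=\{|\mathrm{Re}\,u|<7,\ |\mathrm{Im}\,u|<\Delta+8,\ |\mathrm{Im}(v-\kappa u)|<\rho_1+8\}.$$
Since $G$ commutes with $S$, the map $E_1$ commutes with $R$ wherever both compositions are defined.

*Step 2: the cut.* Let
$$\gamma(s)=\frac{2\pi\kappa s}{b\sinh2\pi s},\qquad \chi(s)=\frac1{2\pi}\arccos\min\{\tfrac12,\gamma(s)\}.$$
Since $|\gamma'|\le2\pi\gamma$, the function $\chi$ is $1$-Lipschitz. It is even and takes values in $[1/6,1/4]$. We have
$$\mathrm{Im}\,f(\chi(s)+is)=\frac b{2\pi}\cos2\pi\chi(s)\,\sinh2\pi s=\kappa s\,\min\Big\{1,\frac1{2\gamma(s)}\Big\}.$$
By (2.2) this equals $\kappa s$ for $|s|\ge s_0$. Hence it differs from $\kappa s$ by at most $\kappa s_0$ for every $s$. By (2.1), $|f'|\le1/(10\delta)$ for $|\mathrm{Im}\,u|\le\Delta+6$. Consequently $\Phi$ maps
$$D=\{|\mathrm{Im}\,u|<\Delta+5,\ |\mathrm{Im}\,v|<\rho+5,\ |\mathrm{Re}\,u-\chi(\mathrm{Im}\,u)|<10\delta\}$$
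into the part of $U_1$ where $|\mathrm{Re}\,u|<1$ and $|\mathrm{Im}(v-\kappa u)|<\rho_1+6$. Thus
$$E_2=\Phi^{-1}E_1\Phi=\mathrm{id}+O(\varepsilon)$$
is real and exact on $D$, and it commutes with $M$.

*Step 3: regluing.* Apply Lemma 2.1 on $D$, with $T=S$ and $E=E_2$. It gives $\Psi=\mathrm{id}+O(\varepsilon)$ with $\Psi SE_2=S\Psi$. The map $M$ changes $u$ by $\delta$, and changes $\mathrm{Im}\,v$ by at most $1/10$. So $F=\Psi M\Psi^{-1}$ is defined on
$$V'=V\cap\{-5\delta<\mathrm{Re}\,u-\chi(\mathrm{Im}\,u)<1+5\delta\},$$
and $F=M+O(\varepsilon)$ there. On $V'\cap S^{-1}V'$ we have
$$FS=\Psi MSE_2\Psi^{-1}=\Psi SE_2M\Psi^{-1}=SF.$$
The sets $S^jV'$ cover $V$, and only consecutive ones meet. Therefore $F$ extends to $V$, commutes with $S$, and satisfies $|F-M|_V=O(\varepsilon)$.

On the real points of $V'$ put $\Theta=\Psi\Phi^{-1}W$. On the overlap,
$$\Theta S=\Psi\Phi^{-1}SE_1W=\Psi SE_2\Phi^{-1}W=S\Theta.$$
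So $\Theta$ extends to an analytic area-preserving map of the real cylinder that commutes with $S$. By Cauchy's estimates, $\|\Theta-\Phi^{-1}\|_{C^1}=O(\varepsilon)$. The induced map of the torus is a local diffeomorphism homotopic to the identity, so $\Theta\in\mathcal G$.

Finally, $\Theta G=\Psi\Phi^{-1}RW=F\Theta$ on an open set, and hence everywhere. Taking $C_1$ large makes both errors at most $P^{-10}$. □

## 3. Numbers outside $\mathcal H$

Fix $K\ge1$ and put $c_n=K\log(N_n+\ell_n)$. This number will absorb the losses at the scale $q_n$. Given $n_0$ and $h_{n_0}\geq 20$, define
$$w_n=h_n+c_n,\qquad h_{n+1}=Y_n(w_n),\qquad n\ge n_0.\tag{3.1}$$
Call an index $n$ *strong* if $w_n\le\ell_n$.

**Proposition 3.1.** *If $\alpha$ is not Brjuno, there are infinitely many strong indices for any $n_0$ and $h_{n_0}$. If $\alpha$ is Brjuno and $\alpha\notin\mathcal H$, the same holds with $h_{n_0}=20$ for infinitely many choices of $n_0$.*

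The function $Y_n$ is increasing and convex, with $Y_n(0)=1$. For $t\ge0$,
$$t+1\le Y_n(t)\le\min\{e^t,\ e^{\ell_n}(t+1)\}.\tag{3.2}$$
Moreover,
$$Y_n(t)\ge e^{\ell_n/2}\,t\qquad\text{if }t\ge\ell_n.\tag{3.3}$$
Indeed, the function $\ell\mapsto\ell/2+\log(t-\ell+1)$ is concave on $[0,t]$, and it is at least $\log t$ at both ends.

**Lemma 3.1.** *Let $\alpha\notin\mathcal H$ be Brjuno. For infinitely many $n_0$, the sequence*
$$x_{n_0}=(\log N_{n_0})^2,\qquad x_{n+1}=Y_n(x_n)$$
*satisfies $(\log N_n)^2\le x_n<B_n$ for all $n\ge n_0$.*

*Proof.* Since $\alpha$ is Brjuno, $\ell_n=o(N_n)$. The lower bound holds for every large $n_0$, by induction. If $x_n\le\ell_n$, then $x_{n+1}\ge N_n^{\log N_n}\ge(\log N_{n+1})^2$. Otherwise (3.3) gives
$$x_{n+1}\ge e^{\ell_n/2}(\log N_n)^2\ge(\log N_n+\ell_n)^2.$$

Suppose that the upper bound fails for every large $n_0$. Since $Y_n(B_n)>B_{n+1}$, each of these sequences then satisfies $x_n\ge B_n$ for all large $n$. As $\alpha\notin\mathcal H$, there is a sequence $z_m=0$, $z_{n+1}=Y_n(z_n)$, with $z_n<B_n$ for all $n\ge m$. By monotonicity,
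$$z_n<(\log N_n)^2\qquad\text{for all large }n.$$
We shall contradict this by counting exponentials.

By (3.3), we have $z_n\le\ell_n$ infinitely often, since otherwise $z_n$ would grow at least like $\sqrt{N_n}$. Let $n_1<n_2<\dots$ be all such indices beyond a large threshold. Put
$$L_j=\log N_{n_j},\qquad s_j=L_j^2,\qquad \Lambda_j=N_{n_{j+1}}/N_{n_j+1}.$$
By (3.3), $s_{j+1}>z_{n_{j+1}}\ge\sqrt{\Lambda_j}\,\exp z_{n_j}$. Hence $\Lambda_j\le L_{j+1}^4$ and
$$s_j>\exp^{\circ(j-1)}(0),\tag{3.4}$$
where $\circ$ indicates iteration. Since $L_{j+1}=L_j+\ell_{n_j}+\log\Lambda_j$, we also get
$$L_{j+1}\le2(L_j+\ell_{n_j})\le e^{L_j},\qquad \Lambda_j\le e^{4L_j}.\tag{3.5}$$

Fix $j$, and take the sequence $(x_n)$ with $n_0=n_j$. Put $t_j=s_j$ and $t_{i+1}=e^{2t_i}$ for $i\ge j$. By (3.5), $s_i\le t_i$. Also $x_{n_i}\le t_i$, by induction. Indeed, (3.2) and $\sum_{k\ge n}N_n/N_k\le4$ give
$$x_{n_{i+1}}\le\Lambda_i(x_{n_i+1}+4)\le e^{4\sqrt{t_i}}(e^{t_i}+4)\le e^{2t_i}.$$
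For some $i>j$ we have $t_i\ge x_{n_i}\ge B_{n_i}\ge\ell_{n_i}$. Then $L_{i+1}\le4t_i$ by (3.5). With $g(t)=e^{5t}$, this gives
$$s_{i+1}\le16e^{4t_{i-1}}\le g(t_{i-1})\le g^{\circ(i-j)}(s_j).$$

So for every $j$ there is $j'>j$ with $s_{j'}\le g^{\circ(j'-j-1)}(s_j)$. Use this $k$ times, starting from $j=1$. Since $10g(t)\le e^{10t}$ for $t\ge1$, we find $J$ with
$$s_J\le g^{\circ(J-1-k)}(s_1)\le\exp^{\circ(J-1-k)}(10s_1).$$
If $k$ is chosen so that $\exp^{\circ k}(0)\ge10s_1$, this contradicts (3.4). □

*Proof of Proposition 3.1.* Formula (3.1) can be written as
$$\frac{h_{n+1}}{N_{n+1}}=\frac{(w_n-\ell_n)_++\min\{1,e^{w_n-\ell_n}\}}{N_n}.\tag{3.6}$$
If no index $i\ge n$ is strong, summation gives
$$\frac{h_n}{N_n}\ge\sum_{i=n}^{I}\frac{\ell_i-c_i-1}{N_i}\qquad\text{for all }I\ge n.\tag{3.7}$$
We have $c_i\le K\log N_i+\ell_i/2+C_K$, and $\sum(\log N_i)/N_i<\infty$. So (3.7) is impossible if $\alpha$ is not Brjuno.

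Now let $\alpha\notin\mathcal H$ be Brjuno. Take a large $n_0$ from Lemma 3.1, and let $h_{n_0}=20$. For $n\ge n_0$ we have $c_n\le2K\log N_n\le2K\sqrt{x_n}$. As long as $w_n\le x_n$, convexity gives $h_{n+1}\le(w_n/x_n)x_{n+1}+1$. Therefore
$$\frac{h_{n+1}}{x_{n+1}}\le\frac{h_n}{x_n}+\frac{2K+1}{\sqrt{x_n}}.$$
By (3.3) and $e^t\ge2t$, we have $x_{n+1}\ge\min\{2,e^{\ell_n/2}\}x_n$, and so $x_{n+2}\ge\sqrt2\,x_n$. Thus $\sum x_n^{-1/2}\le C/\log N_{n_0}$. If $n_0$ is large enough, induction yields $h_n\le x_n/2<B_n/2$ for all $n\ge n_0$.

If there were only finitely many strong indices, (3.7) would give $h_n\ge B_n-C_K\log N_n$ for all large $n$. This is incompatible with $h_n<B_n/2$ and $B_n>(\log N_n)^2$. □

*Remark 3.1.* By (3.2), $h_n\ge20$ for all $n\ge n_0$. By (3.6) and the bound $c_n-\ell_n\le K\log N_n+C_K$, we also have $h_n/N_n\le h_{n_0}/N_{n_0}+1$, provided that $n_0$ is large.

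## 4. Construction of the diffeomorphism

Let $\alpha\notin\mathcal H$. Fix an integer $k\ge\max\{C_1+2,\,l+1\}$, and put $K=k+20$. If $\alpha$ is Brjuno, take $h_{n_0}=20$. Otherwise take $h_{n_0}=8\pi rN_{n_0}$, where $r\ge1$ is the prescribed width. Choose $n_0$ as in Proposition 3.1, and large in terms of $k$, $\varepsilon$ and the prescribed width, if there is one.

**4.1. Parameters.** Let $n_1<n_2<\dots$ be the indices $n\ge n_0$ with $\ell_n\ge c_n$. They include all the strong indices. Put
$$Q_j=q_{n_j},\qquad \sigma_j=\frac{h_{n_j}}{2\pi N_{n_j}}.$$
Fix $j$. We write $n=n_j$, $q=Q_j$ and $Q=Q_{j+1}$, and we omit the index $n$ from $N,\ell,c,h,w$. Then
$$Q\ge\tfrac12Ne^\ell\ge q^K.\tag{4.1}$$
Define
$$P=2Q,\qquad \delta=q\alpha-p_n,\qquad \Delta=q\sigma_j,\qquad \rho=q,\qquad b=e^{\ell-2\pi\Delta}q^{-k-2},$$
$$s_0=\frac{q\,(w-\ell)_+}{2\pi N},\qquad d=\frac{\min\{1,e^{w-\ell}\}}{2\pi N}.$$
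Remark 3.1 gives $1\le\Delta\le q^2$. Since $c\le\ell$, we have $s_0\le\Delta$. Also $|\delta|=e^{-\ell}/N\ge1/P$, and
$$|\delta|\,b\,e^{2\pi\Delta}\le q^{-k-3},\qquad b\le2Qq^{-k-3}.\tag{4.2}$$
By (3.6), the ratio $h_i/N_i$ does not decrease at an index with $\ell_i<c_i$. Therefore
$$\sigma_{j+1}\ge\frac{s_0}q+d,\qquad \sigma_1\ge\frac{h_{n_0}}{2\pi N_{n_0}}.\tag{4.3}$$

**4.2. Directions of the shears.** Put $m_1=1$. We choose inductively integers $m_{j+1}$, coprime to $Q_{j+1}$, such that
$$\frac d{4q^2}\le\frac{m_j}q-\frac{m_{j+1}}Q\le\frac d{2q^2}.\tag{4.4}$$
To see that this is possible, put $t=Q/N_{n+1}\ge1/2$. Since $\min\{\ell,w\}\ge c$, the interval allowed for $m_{j+1}$ has length
$$\frac{Qd}{4q^2}=\frac{t\,e^{\min\{\ell,w\}}}{8\pi q^2}\ge\frac{t\,(N+\ell)^{K-2}}{8\pi}.$$
On the other hand, $(\log Q)^2=(\log t+\log N+\ell)^2\le Ct(N+\ell)^2$. By a theorem of Iwaniec [I], there is an absolute constant $C$ such that, for every $Q\ge2$, each interval of length $C(\log Q)^2$ contains an integer coprime to $Q$. So $m_{j+1}$ exists.

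The decrement in (4.4) is at most $Q_j^{-3}$, so $0<m_j<Q_j$ for all $j$. Define $\kappa$ by
$$\frac1{q^2\kappa}=\frac{m_j}q-\frac{m_{j+1}}Q.$$
Then $2/d\le\kappa\le4/d$. The right side is at least $1/(qQ)$, so also $\kappa\le Q/q$.

Consider the tubes
$$V_j=\{|\mathrm{Im}(x+m_jy/Q_j)|<\sigma_j,\ |\mathrm{Im}\,y|<Q_j^2\}.$$
At step $j$ we use the area-preserving coordinates
$$u=qx+m_jy,\qquad v=y/q.$$
This linear change and its inverse have norm at most $2q$. Since $m_j$ and $q$ are coprime, the lattice $\mathbb Z^2$ is generated in these coordinates by $(0,1)$ and a vector $(1,\nu)$. The rotation $R_\alpha$ has the lift $R(u,v)=(u+\delta,v-p_n\nu)$. We are thus in the setting of Section 2, with $V=V_j$.

**Lemma 4.1.** *These parameters satisfy the assumptions of Proposition 2.1, and $U\subset V_{j+1}$. If $n_j$ is strong, then $b\ge q^{18}$.*

*Proof.* The bounds on the parameters and (2.1) follow from the estimates above. Condition (2.2) says that $b\sinh t/t\ge2\kappa$ for $t>t_0:=2\pi s_0$. Put $\vartheta=q/N\in[1/2,1]$, so that $2\pi\Delta=\vartheta h$.

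Suppose that $w\le\ell$. Then
$$b\ge e^{\ell-w}e^cq^{-k-2}\ge e^{\ell-w}N^{18},\qquad \kappa\le8\pi Ne^{\ell-w}.$$
So $b\ge2\kappa$, which gives (2.2), and also $b\ge q^{18}$.

Suppose that $w>\ell$. Then $\kappa\le8\pi N$ and $t_0=\vartheta(w-\ell)\le2\pi q^2$. Since $\ell\ge c$,
$$be^{t_0}=q^{-k-2}e^{(1-\vartheta)\ell+\vartheta c}\ge N^{18}.$$
The function $\sinh t/t$ is increasing and is at least $e^t/(1+2t)$. This gives (2.2) again.

By the definition of $\kappa$,
$$x+\frac{m_{j+1}}Qy=-\frac{v-\kappa u}{q\kappa}.$$
On $U$ the imaginary part of this expression has modulus less than $s_0/q+2/\kappa$. By (4.3) and $\kappa\ge 2/d$, this is at most $\sigma_{j+1}$. Finally, on $U$,
$$|\mathrm{Im}\,y|\le q\big(q+10+\kappa(2\Delta+10)\big)\le q(q+10)+Q(2q^2+10)<Q^2.\qquad\square$$

**4.3. The approximations and their limit.** Fix $J$, and put $F_{J+1}=R_\alpha$. By descending induction we construct maps
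$$F_j\in\mathcal A_\alpha,\qquad |F_j-R_\alpha|_{V_j}\le Q_j^{-k},\qquad j=J,\dots,1.\tag{4.5}$$
Suppose that $F_{j+1}$ is given. In the coordinates of step $j$ it is within $2qQ^{-k}\le P^{-C_1}$ of $R$ on $U$. Proposition 2.1, with $G=F_{j+1}$, gives
$$F_j=\Theta_j\circ F_{j+1}\circ\Theta_j^{-1}\in\mathcal A_\alpha.$$
By (4.2), $|M-R|_V\le q^{-k-3}$. In the coordinates $(x,y)$ we therefore have $|F_j-R_\alpha|_{V_j}\le2q(P^{-10}+q^{-k-3})\le q^{-k}$, which is (4.5).

In the coordinates $(x,y)$, Proposition 2.1 together with (4.1) and (4.2) also gives
$$|F_j-M|_0\le2qP^{-10},\qquad \mathrm{Lip}\,\Theta_j\le4q^2(b+3)\le\frac Q{q^2},\tag{4.6}$$
$$\mathrm{Lip}\,M^t\le4q^2(2b+1)\le Q\qquad\text{for all }t\in\mathbb Z.\tag{4.7}$$

Write $F^{(J)}$ for the map $F_1$ obtained in this way. The tube $V_1$ contains $A^{\sigma_1/2}$. By Montel's theorem, a subsequence of $F^{(J)}$ converges uniformly on $A^{\sigma_1/4}$ to a map $F$. This map has Jacobian $1$ and is homotopic to the identity, so it is an analytic diffeomorphism of $\mathbb T^2$. It satisfies
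$$|F-R_\alpha|_{\sigma_1/4}\le Q_1^{-k}.$$
Since $\sigma_1\ge1/Q_1$, Cauchy's estimates give $\|F-R_\alpha\|_{C^l}\le C_k/Q_1<\varepsilon$. If $\alpha$ is not Brjuno, then $\sigma_1/4\ge r$ by (4.3), and so $|F-R_\alpha|_r<\varepsilon$.

## 5. Unique ergodicity and weak mixing

**Lemma 5.1.** *Let $j\ge2$ be such that $n_j$ is strong, and put $T=\lfloor N_{n_j+1}\rfloor$. Let $J\ge j$, let $\psi$ be a $1$-Lipschitz function on $\mathbb T^2$ with zero mean, and let $|\zeta|=1$. Then*
$$\Big|\frac1T\sum_{t=0}^{T-1}\zeta^t\,\psi\circ(F^{(J)})^t\Big|_0\le\frac C{Q_{j-1}}.$$

*Proof.* We keep the notation of step $j$, so $T=\lfloor1/|\delta|\rfloor$. The map $Z=\Theta_1\circ\dots\circ\Theta_{j-1}$ preserves area, and $F^{(J)}Z=ZF_j$. So it suffices to estimate the same average for $F_j$ and the zero-mean function $\psi_j=\psi\circ Z$. By (4.6),
$$\mathrm{Lip}\,\psi_j\le\prod_{i<j}\frac{Q_{i+1}}{Q_i^2}\le\frac q{Q_{j-1}}.$$

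A telescoping sum, with (4.6) and (4.7), gives $|F_j^t-M^t|_0\le TQ\cdot2qP^{-10}\le q^{-2}$ for $t\le T$. We may therefore replace $F_j$ by $M$, at the cost of an error $1/q$.

Next, convolve $\psi_j$ in each variable with a Jackson kernel of degree less than $q$. This kernel is nonnegative, with integral $1$ and first absolute moment at most $C/q$. We obtain a trigonometric polynomial within $C/Q_{j-1}$ of $\psi_j$. Its coefficients are bounded by $1$, and its frequencies $\xi\in\mathbb Z^2$ satisfy $0<|\xi|<q$. There are fewer than $4q^2$ such frequencies. It is thus enough to bound the average by $Cq^{-6}$ for each of the characters
$$e^{2\pi i(\xi_1x+\xi_2y)}=e^{2\pi i(\xi_1u/q+Lv)},\qquad L=q\xi_2-m_j\xi_1.$$
Since $m_j$ is coprime to $q$ and $0<|\xi|<q$, we have $1\le|L|\le2q^2$.

The iterates of $M$ are
$$M^t(u,v)=\big(u+t\delta,\ v+t\nu'+f(u)-f(u+t\delta)\big).$$
So the sum to be estimated is $\sum_{t<T}e^{2\pi i\phi(t)}$, where $\phi(t)+Lf(u+t\delta)$ is a real affine function of $t$. By (4.2), the oscillation of $\phi'$ is at most $2|L\delta|b\le1$. Also
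$$|\phi''(t)|\ge b\delta^2\,|\sin2\pi(u+t\delta)|.$$

We use van der Corput's lemma [Z, Ch. V, §4]: if $|\phi''|\ge\lambda>0$ on $[t_1,t_2]$, then
$$\Big|\sum_{t_1<t\le t_2}e^{2\pi i\phi(t)}\Big|\le\big(|\phi'(t_2)-\phi'(t_1)|+2\big)\big(4\lambda^{-1/2}+C\big).$$
At most $C(b^{-1/3}T+1)$ integers $t\in[0,T]$ satisfy $|\sin2\pi(u+t\delta)|<b^{-1/3}$. The others lie in at most three intervals on which the lemma applies with $\lambda=b^{2/3}\delta^2$. Since $T\ge b\ge q^{18}$, the whole sum is at most $Cb^{-1/3}T\le Cq^{-6}T$. □

*Proof of Theorem 1.1.* It remains to establish the ergodic properties of the map $F$ of Section 4.3. The time $T$ in Lemma 5.1 does not depend on $J$, so the estimate also holds for $F$. By Proposition 3.1 it is available for infinitely many $j$.

Let $\mu$ be an $F$-invariant probability measure. Integrating the estimate with $\zeta=1$ and letting $j\to\infty$, we get $\int\psi\,d\mu=0$ for every Lipschitz $\psi$ with zero mean. Hence $\mu$ is the Lebesgue measure.

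Let $g\in L^2$ satisfy $g\circ F=\zeta g$ with $|\zeta|=1$. Then $\int\psi g=\int\zeta^t(\psi\circ F^t)\,g$ for every $t$. Averaging over $t$ and letting $j\to\infty$, we get $\int\psi g=0$ for the same functions $\psi$. So $g$ is constant, and $F$ is weakly mixing. □

## 6. A mixing diffeomorphism for every $\alpha$

The rotation $R_\alpha$ is the time-one map of the constant vector field $\omega=(\alpha,1)$ on $\mathbb T^2$. Consider the divergence-free fields
$$X_a(x,y)=\big(\alpha(1-a\cos2\pi y),\ 1-a\cos2\pi x\big),\qquad0\le a\le1.$$
Let $g_a$ be the inverse of $x\mapsto x-\frac a{2\pi}\sin2\pi x$. In the coordinates $(\xi,\eta)$ given by $x=g_a(\xi)$, $y=g_a(\eta)$, the field $X_a$ becomes $\omega/(g_a'(\xi)g_a'(\eta))$.

**Lemma 6.1.** *For every $a\in[0,1]$, the time-one map of $X_a$ belongs to $\overline{\mathcal A_\alpha}$.*

*Proof.* Suppose first that $a<1$. Let $g-\mathrm{id}$ be a long partial sum of the Fourier series of $g_a-\mathrm{id}$. Then $\varrho(\xi,\eta)=g'(\xi)g'(\eta)$ is a positive trigonometric polynomial with mean $1$. Let $X^g$ be the image of the field $\omega/\varrho$ under $g\times g$.

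Since $\alpha$ is irrational, the equation $\partial_\omega\varphi=\varrho-1$ has a trigonometric polynomial solution. The map $Z_0=\mathrm{id}+\varphi\,\omega$ has Jacobian $\varrho$, so it is a diffeomorphism of the torus. It sends $\omega/\varrho$ to $\omega$. Thus $Z_0\circ(g\times g)^{-1}$ preserves area, is homotopic to the identity, and sends $X^g$ to $\omega$. The time-one map of $X^g$ therefore lies in $\mathcal A_\alpha$.

As the length of the partial sum grows, $g\to g_a$ and $g^{-1}\to g_a^{-1}$ uniformly on a complex strip. Hence $X^g\to X_a$ on some $A^r$, and the time-one maps converge on a thinner strip. This proves the lemma for $a<1$.

As $a\to1$, the time-one maps of $X_a$ converge in some $\mathrm{Diff}_r$ to that of $X_1$. Since $\overline{\mathcal A_\alpha}$ is closed, the case $a=1$ follows. □

We use Kochergin's theorem [K] in the following form. *Let $\varphi$ be a positive function on the circle, smooth away from $0$. Suppose that, for some $c>0$ and $0<\gamma<1$,*
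$$\varphi^{(i)}(h)\sim\frac{d^i}{dh^i}\,c|h|^{-\gamma}\quad\text{as }h\to0,\qquad i=0,1,2.$$
*Then the special flow under $\varphi$ over any irrational rotation is mixing.*

*Proof of Theorem B.* Let $\phi^t$ be the flow of $X_1$. By Lemma 6.1, $\phi^1\in\overline{\mathcal A_\alpha}$.

The only zero of $X_1$ is the origin, and $x+y$ increases along all other orbits. So the circle $\Sigma=\{x+y=1/2\}$ is transversal to the flow. On $\mathbb R^2$ the function $h=\xi-\alpha\eta$ is an analytic Hamiltonian of $X_1$, up to sign. It identifies $\Sigma$ with $\mathbb R/(1+\alpha)\mathbb Z$, and the return map is $h\mapsto h-1$. This is an irrational rotation.

The return time $\varphi$ is positive and analytic except at $h=0$, where the orbit tends to the origin. Put $G=g_1'$. Let $\beta$ be a smooth function supported in $(-1/4,1/4)$ and equal to $1$ near $0$. For small $h\ne0$, the return time differs by a smooth function from
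$$I(h)=\int G(h+\alpha\eta)\,(\beta G)(\eta)\,d\eta=|h|\int G\big(h(1+\alpha s)\big)\,(\beta G)(hs)\,ds.$$
Near $0$, the function $g_1(t)$ is an odd analytic function of $t^{1/3}$ with nonzero linear term. Therefore, for some $c_0>0$,
$$(t\partial_t)^iG(t)\sim(-2/3)^i\,c_0|t|^{-2/3},\qquad i=0,1,2.$$
Apply $(h\partial_h)^i$ to the last expression for $I(h)$. The function $|s(1+\alpha s)|^{-2/3}$ is integrable on $\mathbb R$, so dominated convergence gives
$$(h\partial_h)^iI(h)\sim(-1/3)^i\,|h|^{-1/3}\,c_0^2\int_{\mathbb R}|s(1+\alpha s)|^{-2/3}ds,\qquad i=0,1,2.$$
Kochergin's theorem applies with $\gamma=1/3$. Hence the flow, and with it $\phi^1$, is mixing for the Lebesgue measure.

Let $\mu$ be a $\phi^1$-invariant probability measure with $\mu\{0\}=0$. The measure $\bar\mu=\int_0^1\phi^t_*\mu\,dt$ is invariant under the flow. By recurrence, it gives no mass to the two orbits asymptotic to the origin. It therefore comes from a finite invariant measure of the rotation on $\Sigma$. This rotation is uniquely ergodic, so $\bar\mu$ is the Lebesgue measure.

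The Lebesgue measure is ergodic for $\phi^1$, and every $\phi^t_*\mu$ is $\phi^1$-invariant. Hence $\phi^t_*\mu=\bar\mu$ for almost every $t$, and so $\mu=\bar\mu$. □

## 7. Density

*Proof of Theorem A.* Let $Z\in\mathrm{Diff}(\mathbb T^2)$ preserve area. If $F_i\to F$ in some $\mathrm{Diff}_r$, then $ZF_iZ^{-1}\to ZFZ^{-1}$ in $\mathrm{Diff}_{r'}$ for a small $r'>0$. Indeed, the maps $F_i$ are real and uniformly Lipschitz on $A^{r/2}$. So the maps $F_iZ^{-1}$ send a thin strip into a strip on which $Z$ is holomorphic with bounded derivative.

Consequently, if $F$ is given by Theorem 1.1, then $ZFZ^{-1}$ belongs to $\overline{\mathcal A_\alpha}$. It is again uniquely ergodic and weakly mixing.

By Theorem 1.1 we can let $F$ tend to $R_\alpha$ in the $C^\infty$ topology. If $\alpha$ is not Brjuno, we can let it tend to $R_\alpha$ in $\mathrm{Diff}_1$. Then $ZFZ^{-1}$ tends to $ZR_\alpha Z^{-1}$, in the $C^\infty$ topology in the first case and for $\tau$ in the second. Since $\mathcal A_\alpha$ is dense in $\overline{\mathcal A_\alpha}$ for both topologies, the theorem follows. □
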